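\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The Lee-Yang Program for the Random-Cluster Model]{The Lee-Yang Program
for the Random-Cluster Model.\\ Absence of First-Order Transitions for
$1\le q\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lee-Yang theorem implies that an Ising ferromagnet cannot order while its
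susceptibility stays bounded. We prove the same for the random-cluster model
with any cluster weight $1\le q\le2$, although the circle theorem itself fails
for $q$ slightly below $2$. On $\ZZ^d$, in every dimension $d\ge2$, the
susceptibility and the correlation length diverge at the critical point. For
$q<2$ the free and wired percolation probabilities satisfy
$\theta^0\ge(2-q)\theta^1$ on every graph, so an ordered phase never coexists
with a disordered one. Both results come from a bound on the influence of one
vertex on another in a finite graph, which also extends Simon's inequality to
all $q\in[1,2]$.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In 1952 Lee and Yang \cite{LY} proved that the partition function of an Ising
ferromagnet vanishes only on the unit circle of the fugacity plane. Borcea and
Br\"and\'en \cite{BB1,BB2} later traced the known proofs of this theorem, and
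of its relatives, to a single classification of linear operators preserving
stability. The purpose of the theorem is to restrict the phase transitions that
can occur, and it does so in two ways. It excludes a transition at non-zero
field. It also bounds the magnetization by the field times the zero-field
susceptibility \cite{Ne}, so that spontaneous magnetization cannot appear while
the susceptibility is bounded.

The Ising model is the case $q=2$ of the random-cluster model of Fortuin and
Kasteleyn \cite{FK,Gr}, which has Bernoulli percolation at $q=1$ and the Potts
models at the larger integers. On a finite graph $G=(V,E)$ with edge weights
$v_e\ge0$ its partition function in an external field is the multi-affine
polynomial
\begin{equation}\label{ZG}
Z_G(z)=\sum_{\omega\subseteq E}\ \prod_{e\in\omega}v_e\
\prod_{C}\Big(1+(q-1)\prod_{x\in C}z_x\Big),
\end{equation}
where $C$ runs over the connected components of $(V,\omega)$. As in
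\cite{BB2}, a polynomial is called $\DD$-{\em stable} if it has no zero with
all variables in the open unit disk $\DD$. For $q=2$ the polynomial $Z_G$ is
$\DD$-stable by the Lee-Yang theorem, see \cite[\S 8]{BB2}, and for $q=1$ it is
a positive constant.

On $\ZZ^d$, with $v_e=p/(1-p)$, the model has a free and a wired
infinite-volume measure. Let $\theta^0(p)$ and $\theta^1(p)$ be the
corresponding probabilities that the origin is in an infinite cluster, $p_c$
the critical point, and $\chi(p)$ the mean size of the cluster of the origin
under the free measure. We say that the transition is of {\em first order} if a
disordered and an ordered phase coexist, that is, if
$\theta^0(p_c)=0<\theta^1(p_c)$. One then expects $\chi$ to stay bounded as
$p\uparrow p_c$. The two endpoints $q=1,2$ suggest the following problems.

\begin{problem}\label{prob1}
Decide whether $Z_G$ is $\DD$-stable for all graphs $G$ and all $1\le q\le2$.
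\end{problem}

\begin{problem}\label{prob2}
Show that for $1\le q\le 2$ and every $d\ge2$ the transition on $\ZZ^d$ is not
of first order and the susceptibility diverges at $p_c$.
\end{problem}

Problem \ref{prob2} is part of the standard conjectural phase diagram of the
model \cite{Gr}. On complete graphs \cite{BGJ} and regular trees \cite{Ha} the
transition is continuous precisely for $q\le2$, and on $\ZZ^2$ precisely for
$q\le4$ \cite{DST,DGHMT}. For $d\ge3$ it is known to be discontinuous when $q$
is large \cite{LMMRS}, and when $q\ge3$ is an integer and $d$ is large
\cite{BC}. In the other direction there are the two endpoints. For $q=1$ the
free and wired measures coincide and $\chi$ diverges \cite{AN}. For $q=2$ the
susceptibility diverges \cite{Si} and the transition is continuous \cite{ADS}.
These results rest on tools that belong to a single value of $q$: independence
for $q=1$, and the Lee-Yang theorem, the Griffiths-Hurst-Sherman inequality
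\cite{GHS} or random currents for $q=2$. The transition is known to be sharp
for all $q\ge1$ \cite{DRT}, but sharpness does not determine its order. To our
knowledge, for $1<q<2$ neither phase coexistence nor a bounded correlation
length had been excluded in any dimension $d\ge3$.

In this paper we solve both problems. The answer to Problem \ref{prob1} is
negative, so Problem \ref{prob2} cannot be settled by extending the circle
theorem. Its conclusions nevertheless hold. We prove that
\begin{equation}\label{main1}
\theta^0(p)\ge(2-q)\,\theta^1(p),\qquad 1\le q<2,
\end{equation}
for every $p$ and on every infinite connected locally finite graph, and that on
$\ZZ^d$
\begin{equation}\label{main2}
\chi(p)\ge \frac{c}{p_c-p},\qquad 1\le q\le2,\quad p<p_c,
\end{equation}
with $c=c(d,q)>0$. The constant in \eqref{main1} is best possible. We do not
prove that $\theta^0(p_c)=0$ for $d\ge3$. For $q=1$ that is the question of
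critical Bernoulli percolation, about which \eqref{main1} says nothing. What
\eqref{main1} shows is that continuity of the transition is equivalent to this
property of the free measure. Where the property is known, for instance on all
non-amenable Cayley graphs, we obtain continuity.

Part A contains the inequalities for finite graphs. In \S\ref{s-pin} we compare
the effects of pinning a vertex to two different colors, using a theorem of van
den Berg, H\"aggstr\"om and Kahn \cite{BHK}. In \S\ref{s-inf} we prove that
external fields in these two colors cannot raise the influence of one vertex on
another above their connection probability at zero field. For $q=2$ this is an
inequality of Ding, Song and Sun \cite{DSS}, and we borrow from them the idea
of an induction in which part of the influence is traded for a change of the
external field. Their argument uses that an Ising spin is a mixture of its two
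pinned values. This is false for $q\ne2$, and the new point is that for $q<2$
the resulting error can be controlled. In \S\ref{s-simon} we deduce Simon's
inequality \cite{Si} for $1\le q\le2$, and in \S\ref{s-fw} we compare free and
wired boundary conditions.

In Part B we apply these results. The order of the transition is treated in
\S\ref{s-order}. In \S\ref{s-ly} we return to the polynomials \eqref{ZG}. We
show that the magnetization has no jump as a function of the field when
$p<p_c$, and we answer Problem \ref{prob1}.

\section*{{\bf A. Inequalities for Random-Cluster Measures}}

In this part graphs are finite, loops and parallel edges are allowed, and each
edge $e$ has a weight $v_e\in[0,\infty)$. The {\em random-cluster measure} on
subsets $\omega$ of the edge set is
$$
\phi_G(\omega)\ \propto\ q^{k(\omega)}\prod_{e\in\omega}v_e ,
$$
where $k(\omega)$ is the number of {\em clusters}, i.e., of connected
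components of $(V,\omega)$. Edges in $\omega$ are {\em open}, and $S\con T$
means that some cluster meets both $S$ and $T$. Unless stated otherwise,
$$
1\le q\le 2,\qquad a=q-1 .
$$
Every inequality in Part A compares continuous functions of $q$, so we assume
$a>0$ in the proofs.

We write $G-e$ and $G/e$ for the deletion and the contraction of an edge, $G-w$
for the deletion of a vertex, and $G/B$ for the graph in which the vertices of
a set $B$ are identified. Vertices keep their names under identification. We
abbreviate
$$
[s]=\frac{s}{1+s}.
$$
The following facts are standard \cite{Gr}. For $x\neq y$ the measure
$\phi_{G/\{x,y\}}$ is $\phi_G$ reweighted by the factor $q$ on $\{x\con y\}$.
Hence an edge $e=xy$ of weight $v$ is open with probability
\begin{equation}\label{edge}
[vr],\quad\text{where}\quad r=\frac{1+a\,\phi_{G-e}(x\con y)}{q},
\end{equation}
and the conditional measures given that $e$ is open or closed are $\phi_{G/e}$
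and $\phi_{G-e}$. Increasing events are positively correlated (the FKG
inequality), and connection probabilities increase when edges are added or
vertices are identified.

\section{Pinning a Vertex}\label{s-pin}

A {\em pinned graph} is a graph $H$ with two distinct marked vertices $\oplus$
and $\ominus$. We equip it with the measure
$\mu_H=\phi_H(\,\cdot\mid\oplus\ncon\ominus)$. For a vertex $y$ let $\pi_+$,
$\pi_-$ and $\pi_0$ be the $\mu_H$-probabilities that $y$ is connected to
$\oplus$, to $\ominus$, and to neither, and set
$$
m_\pm=m^H_\pm(y)=\pi_\pm+\frac{\pi_0}{q}.
$$
For integers $q\ge2$ these are the probabilities that the Potts spin at $y$ has
the color of $\oplus$, respectively $\ominus$. Edges to the marked vertices
then act as external fields in these two colors. Since $a\le1$,
\begin{equation}\label{mm}
m_++a\,m_-\le1,\qquad a\,m_++m_-\le1 .
\end{equation}

Let $y$ be unmarked, so that $\pi_0>0$, and let $H^{y+}$ and $H^{y-}$ be the
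pinned graphs obtained by identifying $y$ with $\oplus$, respectively
$\ominus$. The measure $\mu_{H^{y+}}$ is $\mu_H$ reweighted by $1$, $0$ or
$1/q$ according as $y$ is connected to $\oplus$, to $\ominus$ or to neither.
The normalizing constant is $m_+$. Thus a new edge of weight $s$ between $y$
and $\oplus$ is open with probability $[sm_+]$, and similarly for $\ominus$.
Fix a vertex $o$ and put
$$
F(H)=m_+^H(o),\qquad D_+=F(H^{y+})-F(H),\qquad D_-=F(H)-F(H^{y-}).
$$
Adding the edge $y\oplus$, respectively $y\ominus$, with weight $s$ changes
$F(H)$ into
\begin{equation}\label{add}
F(H)+[sm_+]D_+,\quad\text{respectively}\quad F(H)-[sm_-]D_- .
\end{equation}

For a set $S$ of vertices let $C_S$ be the set of edges lying on open paths
that start in $S$. We recall the following result \cite[Theorem 2.1]{BHK}.

\begin{theorem}[van den Berg-H\"aggstr\"om-Kahn]\label{BHK}
Let $q\ge1$ and let $S,T$ be disjoint sets of vertices. Under
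$\phi_H(\,\cdot\mid S\ncon T)$ any two functions of $(C_S,C_T)$ that are
increasing in $C_S$ and decreasing in $C_T$ have non-negative covariance.
\end{theorem}

\begin{lemma}\label{pin}
With the above notation $D_+\ge0$, $D_-\ge0$, and
$$
a\,m_+D_+\le m_-D_-,\qquad a\,m_-D_-\le m_+D_+ .
$$
\end{lemma}

\begin{proof}
Write $\mu=\mu_H$, $F=F(H)$, $f_\pm=F(H^{y\pm})$, and let $N$ be the event that
$y$ is connected to neither marked vertex. Set
$$
\xi_{S,T}=\frac{1+a\one\{o\con S\}-\one\{o\con T\}}{q},\qquad
\xi=\xi_{\oplus,\ominus},\quad \xi_+=\xi_{\{\oplus,y\},\ominus},\quad
\xi_-=\xi_{\oplus,\{\ominus,y\}} ,
$$
and $f_0=\mu(\xi_-\mid N)$. Then $F=\mu(\xi)$ and
\begin{equation}\label{fpm}
m_+f_+=\mu(\xi_+;\,y\con\oplus)+\tfrac1q\,\mu(\xi_+;N),\qquad
m_-f_-=\mu(\xi_-;\,y\con\ominus)+\tfrac1q\,\mu(\xi_-;N).
\end{equation}
We have $\xi_+=\xi$ on $\{y\con\oplus\}$ and $\xi_-=\xi$ on
$\{y\con\ominus\}$, while on $N$
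$$
\xi_+=\xi_-+\one\{o\con y\},\qquad \xi=\xi_-+\tfrac1q\one\{o\con y\}.
$$
Adding the two identities in \eqref{fpm} therefore gives
\begin{equation}\label{mix}
F=m_+f_++m_-f_--\varepsilon f_0,\qquad\text{where }\
\varepsilon=\frac{(2-q)\pi_0}{q}=m_++m_--1\ge0 .
\end{equation}

We claim that $f_-\le f_0\le f_+$. Take $S=\{\oplus,y\}$ and $T=\{\ominus\}$.
The event $\{S\ncon T\}$ splits into $\{y\con\oplus\}$ and $N$, and by
\eqref{fpm} the number $f_+$ is a convex combination of the conditional means
of $\xi_+$ on these two events. By Theorem \ref{BHK} the first mean, if it is
defined, is at least the second, and the second is at least $f_0$. Now take
$S=\{\oplus\}$ and $T=\{\ominus,y\}$. The number $f_-$ is a convex combination
of $f_0$ and $\mu(\xi_-\mid y\con\ominus)$. The event $\{y\con\ominus\}$ is
increasing in $C_T$, so the latter mean is at most $f_0$ by Theorem \ref{BHK}.
This proves the claim.

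Replacing $f_0$ in \eqref{mix} by $f_+$ and by $f_-$ we get
$$
(1-m_-)f_++m_-f_-\ \le\ F\ \le\ m_+f_++(1-m_+)f_- .
$$
Hence $f_-\le F\le f_+$, $(1-m_-)D_+\le m_-D_-$ and $(1-m_+)D_-\le m_+D_+$. The
lemma now follows from \eqref{mm}.
\end{proof}

\section{The Influence Theorem}\label{s-inf}

For a pinned graph $G$ let $G^\circ$ be the graph obtained by deleting $\oplus$
and $\ominus$. All later results on $1\le q\le2$ depend on the next theorem.

\begin{theorem}\label{influence}
Let $1\le q\le2$, let $G$ be a pinned graph, and let $o,x$ be unmarked
vertices. Then
$$
m_+^{G^{x+}}(o)-m_+^{G^{x-}}(o)\ \le\ \phi_{G^\circ}(o\con x).
$$
\end{theorem}

\begin{proof}
We use induction on the number of edges of $G^\circ$, for all $G$, $o$ and $x$
at once. If $o=x$ both sides equal $1$. If $o\ne x$ and $x$ has no neighbor in
$G^\circ$ other than itself then both sides vanish, since in $G^{x\pm}$ each
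edge at $x$ is a loop or is forced to be closed.

Otherwise let $e=xy$, $y\ne x$, be an edge of $G^\circ$, let $v$ be its weight,
and put $H=G-e$. Denote by $m_\pm,D_\pm$ the quantities of \S\ref{s-pin} for
the vertex $y$ of $H^{x+}$, and by $m'_\pm,D'_\pm$ those for the vertex $y$ of
$H^{x-}$. Set
$$
I=F(H^{x+})-F(H^{x-}),\qquad \pi=\phi_{H^\circ}(x\con y),\qquad
r=\frac{1+a\pi}{q},
$$
and $M_0=\phi_{H^\circ}(o\con x)$, $M_1=\phi_{G^\circ/e}(o\con x)$. By
\eqref{add} and \eqref{edge} we have to show that
\begin{equation}\label{goal}
I+[vm_+]D_++[vm'_-]D'_-\ \le\ [vr]M_1+(1-[vr])M_0 .
\end{equation}

The induction hypothesis for $G/e$ gives
\begin{equation}\label{ih1}
I+D_++D'_-\le M_1 .
\end{equation}
Adding to $H$ an edge $y\oplus$ or $y\ominus$ of any weight $s\ge0$ does not
change $H^\circ$. So by \eqref{add} the hypothesis also gives
\begin{align}
I+[sm_+]D_+-[sm'_+]D'_+&\le M_0,\label{ih2}\\
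I-[sm_-]D_-+[sm'_-]D'_-&\le M_0.\label{ih3}
\end{align}
Finally we apply it to $H$ with $y$ in place of $o$, once as stated and once
with the names of $\oplus$ and $\ominus$ exchanged:
\begin{equation}\label{ih4}
m_+-m'_+\le\pi,\qquad m'_--m_-\le\pi .
\end{equation}

Note that $[vu]-[vr]=(1-[vr])\,v(u-r)/(1+vu)$ for $u\ge0$. Subtracting $[vr]$
times \eqref{ih1} from \eqref{goal}, we see that it suffices to prove
\begin{equation}\label{goal2}
I+\frac{v(m_+-r)}{1+vm_+}\,D_++\frac{v(m'_--r)}{1+vm'_-}\,D'_-\ \le\ M_0 .
\end{equation}
If $m_+\le r$ and $m'_-\le r$ this follows from \eqref{ih2} with $s=0$, because
$D_+,D'_-\ge0$.

Suppose that $m_+>r$. By \eqref{ih4}, \eqref{mm} and the identity
$r=\pi+(1-r)/a$,
\begin{equation}\label{gain}
m'_-\le\pi+m_-\le\pi+\frac{1-m_+}{a}=r-\frac{m_+-r}{a}.
\end{equation}
In particular $m'_-<r<m_+$. Choose
$$
s=\frac{v(m_+-r)}{m_+(1+vr)},\qquad\text{so that}\qquad
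[sm_+]=\frac{v(m_+-r)}{1+vm_+}.
$$
Lemma \ref{pin} for $H^{x-}$ and \eqref{gain} yield
$$
[sm'_+]D'_+\le sm'_+D'_+\le\frac sa\,m'_-D'_-
=\frac{m_+-r}{a}\cdot\frac{m'_-}{m_+}\cdot\frac{v\,D'_-}{1+vr}
\le\frac{v(r-m'_-)}{1+vm'_-}\,D'_- .
$$
Inserting this in \eqref{ih2} gives \eqref{goal2}.

Suppose finally that $m'_->r$. In the same way
$m_+\le\pi+m'_+\le r-(m'_--r)/a$. For $s=v(m'_--r)/(m'_-(1+vr))$ we have
$[sm'_-]=v(m'_--r)/(1+vm'_-)$, and Lemma \ref{pin} for $H^{x+}$ gives
$$
[sm_-]D_-\le\frac sa\,m_+D_+\le\frac{v(r-m_+)}{1+vm_+}\,D_+ .
$$
Now \eqref{goal2} follows from \eqref{ih3}.
\end{proof}

A first consequence is that wiring a set of vertices has a subadditive effect.

\begin{corollary}\label{subadd}
For every graph $G$, every non-empty set $B$ of vertices and every vertex
$o\notin B$,
$$
\phi_{G/B}(o\con B)\le\sum_{y\in B}\phi_G(o\con y).
$$
\end{corollary}

\begin{proof}
Let $B=\{y_1,\dots,y_n\}$ and $t=\phi_{G/B}(o\con B)$. Add isolated vertices
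$\oplus,\ominus$ to $G$, and form $G_j$ by identifying $y_1,\dots,y_j$ with
$\oplus$ and $y_{j+1},\dots,y_n$ with $\ominus$. Then $F(G_n)=t+(1-t)/q$ and
$F(G_0)=(1-t)/q$. By Theorem \ref{influence} with $x=y_j$, the difference
$F(G_j)-F(G_{j-1})$ is at most the probability of $\{o\con y_j\}$ in a subgraph
of $G$. Sum over $j$.
\end{proof}

\begin{remark}
The corollary, and with it the theorem, fails for every $q>2$. If $o$ is joined
to two leaves by edges of weight $v$, $B$ is the set of leaves and
$\tau=v/(v+q)$, then the right-hand side is $2\tau$ and the left-hand side is
$(2\tau+(q-2)\tau^2)/(1+a\tau^2)$. The latter is larger for small $\tau$.
\end{remark}

\section{Simon's Inequality}\label{s-simon}

Next we bound the contribution of a single vertex to a connection probability.
The first bound below will be used in \S\ref{s-fw}, and the second in this
section.

\begin{proposition}\label{three}
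Let $x,y,w$ be distinct vertices of a graph $G$, and put
$$
u=\phi_G(x\con y),\qquad t=\phi_G(x\con w),\qquad
t'=\phi_{G/\{x,y\}}(x\con w).
$$
Then
$$
u-\phi_{G-w}(x\con y)\ \le\ \frac{t\,(t'-t)(1+au)}{(1-t)(1+at)}\ \le\
\phi_G(x\con w)\,\phi_G(w\con y).
$$
\end{proposition}

\begin{proof}
Let $P_0$ be the $\phi_G$-probability that $x,y,w$ are in three different
clusters and $P_3$ the probability that they are in one cluster. Let $P_{xy}$
be the probability that $x\con y\ncon w$, and define $P_{xw}$, $P_{yw}$
likewise. Apply Theorem \ref{influence} with $o=y$, $\ominus=w$ and $\oplus$ a
new isolated vertex. This gives
$$
\phi_{G-w}(x\con y)\ \ge\ \frac{P_{xy}+P_0/q}{1-t}-\frac{P_{xw}+P_0/q}{1+at}.
$$
Substituting $P_0=1-t-P_{xy}-P_{yw}$, $P_{xw}=t-P_3$ and $P_{xy}=u-P_3$ we
obtain
$$
u-\phi_{G-w}(x\con y)\le\frac{t\,\Delta}{(1-t)(1+at)},\qquad\text{where }\
\Delta=P_{yw}+a(P_3-tu).
$$
Reweighting by $q$ on $\{x\con y\}$ shows that $t'=(t+P_{yw}+aP_3)/(1+au)$.
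Hence $\Delta=(t'-t)(1+au)$, which is the first inequality. For the second let
$u'=\phi_G(w\con y)=P_{yw}+P_3$. We have $u\ge P_3$, and $P_3\ge tu'$ by the
FKG inequality. Therefore
$$
\Delta\le u'-\big(1-a(1-t)\big)P_3\le u'(1-t)(1+at).\qedhere
$$
\end{proof}

For $q=2$ the next theorem is due to Simon \cite{Si}, and for $q=1$ it follows
from the van den Berg-Kesten inequality \cite{BK}.

\begin{theorem}\label{simon}
Let $1\le q\le2$. If every path from $x$ to $y$ in $G$ meets a set $W$ of
vertices, and $x,y\notin W$, then
$$
\phi_G(x\con y)\le\sum_{w\in W}\phi_G(x\con w)\,\phi_G(w\con y).
$$
\end{theorem}

\begin{proof}
Delete the vertices of $W$ one at a time. By Proposition \ref{three} and
monotonicity in the graph, deleting $w$ lowers the probability of $\{x\con y\}$
by at most $\phi_G(x\con w)\phi_G(w\con y)$. At the end this probability is
zero.
\end{proof}

\begin{corollary}\label{deriv}
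Write $g(x,y)=\phi_G(x\con y)$ and $J_e=\log(1+v_e)$. For every edge $e=bc$
with $b\neq c$ and all vertices $x,y$,
$$
\frac{\partial g(x,y)}{\partial J_e}\le\frac1q\,
\big(g(x,b)+g(x,c)\big)\big(g(b,y)+g(c,y)\big).
$$
\end{corollary}

\begin{proof}
We may assume $x\ne y$. Join a new vertex $w$ to $b$ and $c$ by two edges of
weight $\delta$. For connections between the old vertices this is the same as
adding an edge of weight $\delta^2/(q+2\delta)$ parallel to $e$, and hence the
same as increasing $J_e$ by $\delta^2/q+O(\delta^3)$. In the new graph
$\{x\con w\}$ has probability $(\delta/q)(g(x,b)+g(x,c))+O(\delta^2)$, and
similarly for $y$. Apply Proposition \ref{three} and let $\delta\to0$.
\end{proof}

\section{Free Versus Wired Boundary Conditions}\label{s-fw}

The sum in Corollary \ref{subadd} is useless when it exceeds $1$. For $q<2$ it
can be replaced by a constant multiple of the probability of the union of the
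events $\{o\con y\}$. For $0\le t\le1$ put
$$
R(t)=\frac{1-t}{1+at},\qquad\text{and let}\qquad
\gamma=\frac{2-q}{q}=\frac{1-a}{1+a}.
$$

\begin{theorem}\label{freewired}
Let $1\le q<2$. For every graph $G$, every vertex $x$ and every non-empty set
$B$ of vertices,
\begin{equation}\label{fw1}
\phi_G(x\ncon B)\le R\big(\phi_{G/B}(x\con B)\big)^{\gamma}.
\end{equation}
In particular,
\begin{equation}\label{fw2}
\phi_G(x\con B)\ge(2-q)\,\phi_{G/B}(x\con B).
\end{equation}
\end{theorem}

\begin{proof}
We prove \eqref{fw1} by induction on the number of edges. If $x\in B$ both
sides vanish. If $x\notin B$ and all edges at $x$ are loops, both sides equal
$1$. Otherwise let $e=xy$, $y\ne x$, be an edge of weight $v$, and let
$K=(G-e)/B$. Denote by $t$, $t_0$ and $t_1$ the probabilities of $\{x\con B\}$
in $G/B$, in $K$ and in $K/\{x,y\}$. Then $t_0\le t_1$ and $t_0<1$. Set
$$
r=\frac{1+a\,\phi_{G-e}(x\con y)}{q},\qquad
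\hat r=\frac{1+a\,\phi_K(x\con y)}{q},\qquad
\lambda=\frac{R(t_1)}{R(t_0)}\in[0,1].
$$
By \eqref{edge} we have $t=(t_0+v\hat rt_1)/(1+v\hat r)$, and therefore
\begin{equation}\label{Rmix}
R(t)=R(t_0)\,\frac{1+\kappa\lambda}{1+\kappa},\qquad\text{where }\
\kappa=v\hat r\,\frac{1+at_1}{1+at_0}.
\end{equation}

We claim that
\begin{equation}\label{rate}
\frac r{\hat r}\ \ge\ 1-\frac{a\,t_0(t_1-t_0)}{(1-t_0)(1+at_0)}
=\frac{1+at_1}{1+at_0}\cdot\frac{1+a\lambda}{q}.
\end{equation}
The equality holds because both expressions are equal to
$$
\frac{1+(a-1)t_0-at_0t_1}{(1-t_0)(1+at_0)}.
$$
If $y\in B$ then $t_1=1$ and $\hat r=(1+at_0)/q$, so the inequality reduces to
$r\ge1/q$. If $y\notin B$ let $w$ be the vertex of $K$ that represents $B$, and
$u=\phi_K(x\con y)$. Since $K-w$ is a subgraph of $G-e$, Proposition
\ref{three} for $K$ gives
$$
1-\frac r{\hat r}=\frac{a\big(u-\phi_{G-e}(x\con y)\big)}{1+au}
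\le\frac{a\big(u-\phi_{K-w}(x\con y)\big)}{1+au}
\le\frac{a\,t_0(t_1-t_0)}{(1-t_0)(1+at_0)} .
$$
This proves \eqref{rate}, which says that $vr\ge\kappa'$, where
$\kappa'=\kappa(1+a\lambda)/q$.

Now condition on the state of $e$ under $\phi_G$ and use the induction
hypothesis for $G-e$ and $G/e$. Since $\lambda^\gamma\le1$,
$$
\phi_G(x\ncon B)\le R(t_0)^\gamma\,\frac{1+vr\lambda^\gamma}{1+vr}
\le R(t_0)^\gamma\,\frac{1+\kappa'\lambda^\gamma}{1+\kappa'} .
$$
By Lemma \ref{elem} in the Appendix and \eqref{Rmix}, the right-hand side is at
most $R(t)^\gamma$. This proves \eqref{fw1}.

The function $1-R(t)^\gamma$ vanishes at $t=0$, and its derivative is
$$
(2-q)\big((1-t)^a(1+at)\big)^{-2/q}\ge2-q,
$$
because $(1-t)^a(1+at)\le e^{-at}e^{at}=1$. Hence \eqref{fw2} follows.
\end{proof}

\section*{{\bf B. Applications}}

We now consider an infinite connected locally finite graph $\GG$ in which every
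edge has weight $p/(1-p)$, $0\le p<1$. Fix a vertex $o$ and an increasing
sequence of finite induced subgraphs $G_n\ni o$ exhausting $\GG$. Let
$\partial G_n$ be the set of vertices of $G_n$ with a neighbor outside $G_n$.
The {\em free} and {\em wired} measures are the weak limits
$$
\phi^0_p=\lim_{n\to\infty}\phi_{G_n},\qquad
\phi^1_p=\lim_{n\to\infty}\phi_{G_n/\partial G_n},
$$
and $\theta^i(p)=\phi^i_p(o\con\infty)$ for $i=0,1$. We use the following
standard facts \cite{Gr,HJL}. On increasing events in $G_n$ one has
$\phi_{G_n}\le\phi_p^0\le\phi_p^1\le\phi_{G_n/\partial G_n}$, and
$\phi_{G_n}(x\con y)$ increases to $\phi^0_p(x\con y)$. The function $\theta^1$
is right-continuous, and $\phi^0_p=\phi^1_p$ whenever $\theta^1(p)=0$.

\section{The Order of the Phase Transition}\label{s-order}

We begin with the statement that holds on all graphs.

\begin{theorem}\label{nocoex}
Let $1\le q<2$. For every $\GG$ and every $p$,
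$$
(2-q)\,\theta^1(p)\le\theta^0(p)\le\theta^1(p).
$$
In particular, the free and wired models have the same critical point $p_c$,
and $\theta^0(p)=0<\theta^1(p)$ is impossible. If $\theta^0(p_c)=0$ then
$\phi^0_{p_c}=\phi^1_{p_c}$ and $\theta^1$ is continuous at $p_c$.
\end{theorem}

\begin{proof}
By \eqref{fw2},
$$
\phi^0_p(o\con\partial G_n)\ge\phi_{G_n}(o\con\partial G_n)
\ge(2-q)\,\phi_{G_n/\partial G_n}(o\con\partial G_n)\ge(2-q)\,\theta^1(p).
$$
Let $n\to\infty$. The other assertions follow from the facts recalled above.
\end{proof}

\begin{remark}
The constant cannot be improved. On the rooted tree in which each vertex has
$k\ge2$ children put $\tau=v/(v+q)$, where $v=p/(1-p)$. Near the critical point
$k\tau=1$ the percolation probabilities of the root satisfy
$\theta=k\tau\theta-b\binom k2\tau^2\theta^2+O(\theta^3)$, with $b=1$ for the
free and $b=2-q$ for the wired measure. Hence $\theta^0/\theta^1\to2-q$ as
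$p\downarrow p_c$. For $q>2$ the two critical points of a regular tree are
different \cite{Ha}.
\end{remark}

H\"aggstr\"om, Jonasson and Lyons \cite{HJL} proved that on a non-amenable
unimodular transitive graph the free measure has no infinite cluster at its own
critical point, for any $q\ge1$. Combining this with Theorem \ref{nocoex} we
obtain the following result, whose analog for $q=2$ is due to Hutchcroft
\cite{Hu}.

\begin{corollary}
Let $1\le q<2$. On every non-amenable unimodular transitive graph, and in
particular on every non-amenable Cayley graph, $\theta^1(p_c)=0$.
\end{corollary}

Let now $\GG=\ZZ^d$, $d\ge2$, so that $0<p_c<1$. Put
$\Lambda_n=\{-n,\dots,n\}^d$ and
$$
\chi(p)=\sum_{x\in\ZZ^d}\phi^0_p(0\con x),\qquad
\frac1{\xi(p)}=-\lim_{n\to\infty}\frac1n\log\phi^0_p\big(0\con(n,0,\dots,0)\big).
$$
Theorem \ref{nocoex} and the next theorem solve Problem \ref{prob2} for $q<2$.
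For $q=2$ it was already known, as recalled in the introduction.

\begin{theorem}\label{diverge}
Let $d\ge2$ and $1\le q\le2$.
\begin{itemize}
\item[(a)] If $S\ni0$ is finite and $W$ is the set of vertices outside $S$ with
a neighbor in $S$, then
$$
\sum_{w\in W}\phi^0_{p_c}(0\con w)\ge1 .
$$
In particular $\chi(p_c)=\infty$.
\item[(b)] For $p<p_c$,
$$
\chi(p)\ge\frac{q}{4d}\left(\log\frac{1-p}{1-p_c}\right)^{-1}.
$$
\item[(c)] The correlation length $\xi(p)$ tends to infinity as
$p\uparrow p_c$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\vartheta_n(p)=\phi_{\Lambda_n/\partial\Lambda_n}(0\con\partial\Lambda_n)$.
We first recall the usual finite-size criterion for the wired measure. If
$0\con\partial\Lambda_{n+k}$ then $0$ is joined to $\partial\Lambda_n$ inside
$\Lambda_n$, and some vertex of $\partial\Lambda_n$ is joined to
$\partial\Lambda_{n+k}$ without using edges of $\Lambda_n$. By comparison of
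boundary conditions the second event has probability at most
$|\partial\Lambda_n|\vartheta_k$, and given the edges outside $\Lambda_n$ the
first has probability at most $\vartheta_n$. Thus
$\vartheta_{n+k}\le|\partial\Lambda_n|\vartheta_n\vartheta_k$, and
$|\partial\Lambda_n|\vartheta_n(p)<1$ implies $\theta^1(p)=0$. Since
$\vartheta_n$ is continuous in $p$, it follows that
\begin{equation}\label{crit}
|\partial\Lambda_n|\,\vartheta_n(p_c)\ge1\qquad\text{for all }n\ge1 .
\end{equation}

Suppose that the sum in (a) equals $\rho<1$. Applying Theorem \ref{simon} in
$\Lambda_n$ and letting $n\to\infty$ we get
$$
\phi^0_{p_c}(0\con x)\le\rho\,\max_{w\in W}\phi^0_{p_c}(w\con x),\qquad
x\notin S\cup W .
$$
By translation invariance this can be iterated, so $\phi^0_{p_c}(0\con x)$
decays exponentially in $|x|$. By Corollary \ref{subadd},
$$
\vartheta_n(p_c)\le\sum_{y\in\partial\Lambda_n}\phi^0_{p_c}(0\con y)
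$$
then decays exponentially in $n$, contrary to \eqref{crit}. This proves the
inequality in (a). Summing it over $S=\Lambda_n$, $n\ge0$, gives
$\chi(p_c)=\infty$.

For (b) we argue as in \cite{AN}. Let $J=-\log(1-p)$ and
$$
\chi_n=\max_{x\in\Lambda_n}\sum_{y\in\Lambda_n}\phi_{\Lambda_n}(x\con y).
$$
This is a locally Lipschitz function of $J$, and $\chi_n\to\chi$ as
$n\to\infty$. Summing Corollary \ref{deriv} over $y$ and over all edges gives
$d\chi_n/dJ\le(4d/q)\chi_n^2$ almost everywhere. Hence
$$
\frac1{\chi_n(p)}\le\frac1{\chi_n(p_c)}+\frac{4d}{q}\log\frac{1-p}{1-p_c},
$$
and (b) follows from (a) as $n\to\infty$.

Finally, the FKG inequality and the symmetries of $\ZZ^d$ give
$\phi^0_p(0\con x)\le e^{-\|x\|_\infty/\xi(p)}$. Thus $\chi\le C(1+\xi)^d$ with
$C=C(d)$, and (c) follows from (b).
\end{proof}

\begin{remark}
For $q<2$, \eqref{crit} and \eqref{fw2} give a bound in finite volume. At $p_c$
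the center of $\Lambda_n$ is connected to $\partial\Lambda_n$ with probability
at least $(2-q)/|\partial\Lambda_n|$, even with free boundary conditions on
$\Lambda_n$ itself.
\end{remark}

\section{External Fields and Lee-Yang Zeros}\label{s-ly}

Let us return to the polynomials \eqref{ZG}. For $h\ge0$ write $Z_G(e^{-h})$
for the value of $Z_G$ when all variables equal $e^{-h}$. The first result
shows that part of the real content of the Lee-Yang theorem survives for $q<2$.

\begin{theorem}\label{field}
Let $1\le q\le2$. For every finite graph $G$ and every $h\ge0$,
$$
0\le\frac{d^2}{dh^2}\log Z_G(e^{-h})\le\sum_{x,y\in V}\phi_G(x\con y).
$$
On $\ZZ^d$, for $p<p_c$, the pressure
$\lim_n|\Lambda_n|^{-1}\log Z_{\Lambda_n}(e^{-h})$ therefore has a Lipschitz
derivative on $h\ge0$. In particular the magnetization has no jump in $h$.
\end{theorem}

\begin{proof}
Form a pinned graph $H$ from $G$ by joining each vertex $y$ to a new vertex
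$\oplus$ by an edge of weight $e^{h_y}-1$, and by adding an isolated vertex
$\ominus$. When all $h_y$ equal $h$, the normalizing constant of $\phi_H$ is
$q^2e^{h|V|}Z_G(e^{-h})$. Increasing $h_y$ by $\delta$ amounts to adding an
edge $y\oplus$ of weight $e^\delta-1$. So the logarithmic derivative of the
normalizing constant with respect to $h_y$ is $m_+^H(y)$, and by \eqref{add}
$$
\frac{\partial m_+^H(o)}{\partial h_y}=m_+^H(y)\,D_+ .
$$
By Lemma \ref{pin} and Theorem \ref{influence} we have
$0\le D_+\le D_++D_-\le\phi_G(o\con y)$. Summing over $o$ and $y$ proves the
inequalities. On $\ZZ^d$ the upper bound is at most $|\Lambda_n|\chi(p)$, and
$\chi(p)<\infty$ for $p<p_c$ by \cite{DRT}.
\end{proof}

The circle theorem itself does not survive, which answers Problem \ref{prob1}.

\begin{proposition}\label{nocircle}
There is $q_0<2$ such that for every $q\in(q_0,2)$ some polynomial $Z_G$ is not
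$\DD$-stable.
\end{proposition}

\begin{proof}
Let $P$ be a path with three edges of weights $\delta,\frac12,\delta$ and with
endpoints $x,y$. Let $G_n$ consist of $n$ copies of $P$ glued at $x$ and $y$,
and give all inner vertices the same variable $z$. For a configuration $\omega$
on $P$ let $\ell(\omega)$ be the number of inner vertices connected to
$\{x,y\}$, and put
$$
U(\omega)=\prod_{e\in\omega}v_e\prod_{C\cap\{x,y\}=\emptyset}
\big(1+az^{|C|}\big),\qquad
A_0=\sum_\omega U(\omega),\qquad A_1=\sum_\omega U(\omega)z^{\ell(\omega)} .
$$
Restricting the last sum to $\{x\ncon y\}$ gives $A_2=A_1-\delta^2z^2/2$. As a
polynomial in $z_x,z_y$, the partition function $Z_{G_n}$ has constant term
$A_0^n$, and the coefficient of $z_xz_y$ is $aA_1^n+a(a-1)A_2^n$. If $Z_{G_n}$
is $\DD$-stable, then setting $z_x=z_y$ and considering the product of the
roots shows that
\begin{equation}\label{roots}
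|aA_1^n+a(a-1)A_2^n|\le|A_0|^n
\end{equation}
for $|z|<1$, and hence for $|z|\le1$.

Take $z=e^{2\pi i/3}$ and first let $a=1$. Then $A_1=z^2\overline{A_0}$ and
$$
A_1=(1+z)^2+\tfrac12(1+z^2)+O(\delta)=\tfrac12z+O(\delta).
$$
So $A_2/A_1=1-\delta^2z+O(\delta^3)$. Since $z$ has negative real part, we may
fix $\delta>0$ such that $|A_2|>|A_1|=|A_0|$. By continuity
$|A_2|>\max(|A_0|,|A_1|)$ for all $a<1$ close to $1$. For such $a$ the
inequality \eqref{roots} fails when $n$ is large.
\end{proof}

\section{Appendix}

It remains to prove the elementary inequality used in \S\ref{s-fw}.

\begin{lemma}\label{elem}
Let $0<a<1$, $\gamma=(1-a)/(1+a)$, $\kappa\ge0$ and $0\le\lambda\le1$, and put
$\kappa'=\kappa(1+a\lambda)/(1+a)$. Then
$$
\frac{1+\kappa'\lambda^\gamma}{1+\kappa'}\le
\left(\frac{1+\kappa\lambda}{1+\kappa}\right)^{\gamma}.
$$
\end{lemma}

\begin{proof}
By continuity we may assume $\kappa>0$ and $0<\lambda<1$. Then
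$\nu=(1+\kappa\lambda)/(1+\kappa)$ lies in $(\lambda,1)$, and
$$
1+\kappa'=\frac{1-\lambda}{\nu-\lambda}\cdot\frac{1+a\nu}{1+a}.
$$
The assertion is that
$(1+\kappa')(\nu^\gamma-\lambda^\gamma)\ge1-\lambda^\gamma$, or equivalently
\begin{equation}\label{dd}
(1+a\nu)\,\frac{\nu^\gamma-\lambda^\gamma}{\nu-\lambda}
-(1+a)\,\frac{1-\lambda^\gamma}{1-\lambda}\ge0 .
\end{equation}
Since $0<\gamma<1$, there is $c>0$ such that
$u^\gamma=c\int_0^\infty s^{\gamma-1}u\,(u+s)^{-1}ds$ for all $u>0$. Hence the
left-hand side of \eqref{dd} equals
$$
c\,(1-\nu)\int_0^\infty\frac{s^\gamma(1-as)}{(1+s)^3}\,\psi(s)\,ds,\qquad
\text{where }\ \psi(s)=\frac{(1+s)^2}{(\lambda+s)(\nu+s)} .
$$
The function $\psi$ is decreasing, so $(1-as)\psi(s)\ge(1-as)\psi(1/a)$ for all
$s>0$. Moreover,
$$
\frac{s^\gamma(1-as)}{(1+s)^3}
=\frac1{1+\gamma}\,\frac{d}{ds}\,\frac{s^{1+\gamma}}{(1+s)^2}
$$
has integral zero over $(0,\infty)$. This proves \eqref{dd}.
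\end{proof}

\end{document}
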